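\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\GL}{\operatorname{GL}}

\title{Subvarieties of generalized Kummer manifolds, fixed loci, and eta products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
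Let $X$ be a hyperk\"ahler manifold of generalized Kummer type with Picard number zero. We prove that its irreducible analytic subvarieties of positive dimension are exactly the positive dimensional components of the fixed loci of groups of automorphisms acting trivially on $H^2(X)$. In particular they are smooth and finite in number, and we count them by means of an eta product. Equivalently, we classify the absolutely trianalytic subvarieties of every manifold of generalized Kummer type, a problem which goes back to Kaledin and Verbitsky in 1998. We also determine the subvarieties of all powers of $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $T$ be a complex torus of dimension two and let $n\geq 3$. The generalized Kummer variety
\[
K=K_{n-1}(T)\subset T^{[n]}
\]
is the fibre over $0$ of the summation map $\Sigma\colon T^{[n]}\to T$ on the Hilbert scheme of $n$ points. A compact K\"ahler manifold $X$ which is deformation equivalent to $K$ is said to be of type $\Kum_{n-1}$. It is an irreducible hyperk\"ahler manifold of dimension $2n-2$ with $b_2=7$. The automorphisms of $X$ acting trivially on $H^2(X,\ZZ)$ form a group
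\[
\Aut_0(X)\cong(\ZZ/n)^4\rtimes\{\pm1\},
\]
which on $K$ is induced by the maps $y\mapsto\pm y+c$ with $nc=0$ \cite{BNS,HT}.

Throughout, a \emph{subvariety} is a closed irreducible analytic subset. It is \emph{trianalytic} for a hyperk\"ahler metric if it is analytic for all the complex structures induced by the metric. It is \emph{absolutely trianalytic} if this holds for every hyperk\"ahler metric on the complex manifold $X$. On a very general deformation, all subvarieties are absolutely trianalytic \cite{V95,SV}.

Verbitsky proved that a very general manifold of type $K3^{[n]}$ has no proper subvarieties other than points \cite{V98}. The same was at first claimed for Kummer type, but the fixed locus of $-1$ is a counterexample, found by Kuznetsov \cite[\S 1, \S 6]{KV}. Kaledin and Verbitsky then showed that, for generic $T$, a trianalytic subvariety of $K$ is birational to the quotient of a torus by a Weyl group \cite{KV}. By work of Ginzburg and Kaledin, only the types $A$, $B$, $C$ can appear \cite{GK}. Soldatenkov and Verbitsky bounded the second Betti number of the normalization from below \cite{SV}, and Kurnosov excluded tori \cite{Kur}. These results restrict what a subvariety can be as an abstract variety. They leave open which subvarieties occur, how they are embedded, and whether they are smooth.

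\subsection{The Main Results.}
We show that automorphisms account for all of them.

\begin{theorem}\label{thm:main}
Let $X$ be a manifold of type $\Kum_{n-1}$ with Picard number zero. The positive dimensional subvarieties of $X$ are exactly the positive dimensional connected components of the fixed loci $X^G$, for the subgroups $G\subset\Aut_0(X)$. In particular they are smooth, and there are finitely many of them.
\end{theorem}

This is a consequence of a statement which holds for every complex structure.

\begin{theorem}\label{thm:abs}
Let $X$ be any manifold of type $\Kum_{n-1}$. A positive dimensional subvariety of $X$ is absolutely trianalytic if and only if it is a connected component of $X^G$ for some $G\subset\Aut_0(X)$.
\end{theorem}

On $K$ the subvarieties can be written down as follows. Let $\Gamma\subset T$ be a subgroup of order $g$, where $n=gm$. Let $\theta\colon T\to T'=T/\Gamma$ be the quotient map and let $\bar c\in T'$. We consider two kinds of data, each defining a subvariety of $T^{[n]}$ of dimension $2d$.

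\begin{itemize}
\item[(A)] Suppose that $m=d+1$ with $d\geq2$. Take the closure of the set of subschemes
\[
\theta^{-1}\{\bar y_0,\dots,\bar y_d\},
\]
where the $\bar y_i\in T'$ are distinct and have sum $\bar c$.
\item[(B)] Attach an integer $j_{\bar p}\geq0$ to each of the $16$ points $\bar p\in T'$ with $2\bar p=\bar c$. Suppose that $m=2d+\sum_{\bar p} j_{\bar p}(j_{\bar p}+1)/2$ with $d\geq1$. Take the closure of the set of subschemes
\[
\theta^{-1}\Bigl(\{\bar y_1,\bar c-\bar y_1,\dots,\bar y_d,\bar c-\bar y_d\}\sqcup\bigsqcup_{\bar p}\operatorname{Spec}\OO/\mm_{\bar p}^{\,j_{\bar p}}\Bigr),
\]
where the $\bar y_i\in T'$ are general.
\end{itemize}

The map $\Sigma$ is constant on each of these subvarieties. We call the datum \emph{admissible} if the constant is $0$.

\begin{theorem}\label{thm:list}
Suppose that $\NS(T)=0$ and $\End(T)=\ZZ$. The construction above is a bijection from the admissible data to the positive dimensional absolutely trianalytic subvarieties of $K$. Each of these is a component of a fixed locus $K^G$ with $G\subset \Aut_0(K)$. It has type $\Kum_d$ in case \textup{(A)} and type $K3^{[d]}$ in case \textup{(B)}.
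\end{theorem}

To count the subvarieties, let $s(g)$ be the number of subgroups of order $g$ in $(\QQ/\ZZ)^4$. Define $r(k)$ by
\[
\sum_{k\in\ZZ} r(k)z^k=\Bigl(\sum_{j\geq0}z^{j(j+1)/2}\Bigr)^{16}=z^{-2}\,\frac{\eta^{32}(2\tau)}{\eta^{16}(\tau)},\qquad z=e^{2\pi i\tau},
\]
where $\eta$ is Dedekind's function and the second equality is Gauss's identity.

\begin{theorem}\label{thm:count}
Let $X$ be as in Theorem~\ref{thm:main}. Every positive dimensional subvariety of $X$ has type $K3^{[d]}$ with $d\geq1$ or type $\Kum_d$ with $d\geq2$. The number of type $K3^{[d]}$ is
\[
\frac1{16}\sum_{gm=n}g^3s(g)\,m^4\,r(m-2d).
\]
The number of type $\Kum_d$ is $g^3s(g)$ if $n=g(d+1)$ for an integer $g$, and is zero otherwise.
\end{theorem}

Appendix~\ref{app:table} lists these numbers for $n\leq6$.

\begin{remark}
The fixed loci themselves are well studied. See Oguiso \cite{Og} for translations, Hassett and Tschinkel \cite{HT} for fourfolds, Floccari \cite{Fl} for sixfolds, and Kamenova, Mongardi and Oblomkov \cite{KMO1,KMO2} for arbitrary dimension. Our contribution is that there are no other subvarieties.

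The parametrization by a torus in \S\ref{ss:param} is essentially due to Kaledin and Verbitsky \cite{KV}. Two further steps follow Verbitsky's treatment of $K3^{[n]}$ \cite{V98}: the reduction to powers of maximal ideals, and the comparison of Beauville--Bogomolov forms. We describe a component of a fixed locus by free orbits together with a rigid subscheme, and so compare it with a Hilbert scheme of the resolved quotient. This technique is used in \cite{KMO1} and by Bryan and Gyenge \cite[\S 5]{BG}.
\end{remark}

\subsection{Consequences of the Main Results.}
The first corollary can be read off from Theorem~\ref{thm:count}.

\begin{corollary}
If $X$ has type $\Kum_{n-1}$ and Picard number zero, the largest dimension of a proper subvariety is $2\lfloor n/2\rfloor$. For $n=3$, the only proper subvarieties of positive dimension are the $81$ $K3$ surfaces fixed by the involutions in $\Aut_0(X)$.
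\end{corollary}

\begin{corollary}\label{cor:metric}
Let $X$ be any manifold of type $\Kum_{n-1}$. Fix a hyperk\"ahler metric such that no nonzero class in $H^2(X,\ZZ)$ is orthogonal to all its K\"ahler forms. Then every positive dimensional trianalytic subvariety is a component of $X^G$ for some $G\subset\Aut_0(X)$.
\end{corollary}

\begin{corollary}\label{cor:powers}
Let $X$ be as in Theorem~\ref{thm:main}. After a permutation of coordinates, every subvariety of $X^N$ is a product of points and of subvarieties of the form
\[
\{(x,\varphi_2(x),\dots,\varphi_s(x)):x\in Z_1\},
\]
where the $Z_i\subset X$ are subvarieties as in Theorem~\ref{thm:main} and the $\varphi_i\colon Z_1\to Z_i$ are isomorphisms.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} fails for Picard number one, as the Hilbert--Chow divisor in $K$ shows. We do not treat O'Grady's two deformation types.
\end{remark}

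\subsection{Structure of paper.}
Section~\ref{sec:reduction} reduces Theorems~\ref{thm:main} and~\ref{thm:abs} to Theorem~\ref{thm:list}. Section~\ref{sec:global} shows that the points of a subscheme moving in an absolutely trianalytic subvariety of $K$ form one of two configurations. Section~\ref{sec:local} computes a degree attached to a collision of fat points. In Section~\ref{sec:proof} we compare quadratic forms and prove Theorem~\ref{thm:list}. Section~\ref{sec:count} contains the proofs of Theorem~\ref{thm:count} and the corollaries. The elementary inequality on which the comparison rests is proved in Appendix~\ref{app:ineq}.

\section{Reduction to the generalized Kummer variety}\label{sec:reduction}

Let $X$ be an irreducible hyperk\"ahler manifold with complex structure $I$, holomorphic symplectic form $\sigma$, and Beauville--Bogomolov form $q$. A hyperk\"ahler metric induces a sphere of complex structures $L$. Their K\"ahler classes $\omega_L$ form a sphere for $q$ in the span of $\omega_I$, $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. For a subvariety $Z$ of positive dimension we put
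\[
F_Z(\beta)=\int_Z\beta^{\dim Z},\qquad\beta\in H^2(X,\CC).
\]
We use three results of Verbitsky.

\begin{enumerate}
\item[(V1)] On a compact hyperk\"ahler manifold, Wirtinger's inequality gives $F_Z(\omega_L)\leq F_Z(\omega_I)$. Equality holds for all $L$ if and only if $Z$ is trianalytic \cite{V95}.
\item[(V2)] The normalization $\widetilde Z$ of a trianalytic subvariety is smooth and does not depend on $L$. It is immersed as a hyperk\"ahler submanifold, and is therefore totally geodesic \cite{V99}.
\item[(V3)] Two deformation equivalent irreducible hyperk\"ahler manifolds are joined by a finite chain of moves $(X,I)\rightsquigarrow(X,L)$, each taken with respect to some hyperk\"ahler metric \cite{V96}; see also \cite[\S1.1]{SV}.
\end{enumerate}

The next two lemmas are known (compare \cite[\S1]{SV} and \cite[Theorem~2.1]{HT}). We include the short proofs.

\begin{lemma}\label{lem:criterion}
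A positive dimensional subvariety $Z$ is absolutely trianalytic if and only if $\dim Z=2d$ is even and $F_Z$ is a constant multiple of $q^d$.
\end{lemma}

\begin{proof}
The condition is sufficient by (V1). Conversely, let $Z$ be absolutely trianalytic. Its tangent spaces are quaternionic, so $\dim Z=2d$. By (V1), for each K\"ahler class $\omega$ the function $F_Z/q^d$ is constant on the span of $\omega$, $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$. All these spaces contain $\operatorname{Re}\sigma$, and their union contains an open subset of $H^2(X,\RR)$.
\end{proof}

\begin{lemma}\label{lem:transport}
Every component of $X^G$, for $G\subset\Aut_0(X)$, is smooth and absolutely trianalytic. The manifolds $(X,I)$ and $(X,L)$ have the same group $\Aut_0$ and the same absolutely trianalytic subvarieties.
\end{lemma}

\begin{proof}
An element of $\Aut_0(X)$ preserves $\sigma$. It also preserves each hyperk\"ahler metric, since the Ricci flat metric in a K\"ahler class is unique. So it preserves every induced complex structure. This proves the first statement and, by symmetry, the equality of the groups.

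An absolutely trianalytic subvariety of $(X,I)$ is a subvariety of $(X,L)$ with the same homology class. The criterion of Lemma~\ref{lem:criterion} depends only on this class.
\end{proof}

\begin{lemma}\label{lem:hodge}
Suppose that $b_2(X)=7$ and that $X$ has Picard number zero. Let $h$ be the operator acting on $H^{2,0}$, $H^{1,1}$, $H^{0,2}$ by $1$, $0$, $-1$. A rational homogeneous polynomial $F$ on $H=H^2(X,\QQ)$ which is annihilated by $h$ is a multiple of a power of $q$.
\end{lemma}

\begin{proof}
Let $\mathfrak g\subset\mathfrak{so}(H,q)$ be the annihilator of $F$, so that $h\in\mathfrak g_\CC$. A $\mathfrak g$-submodule of $H$ is a Hodge substructure. Either it or its orthogonal complement has type $(1,1)$, and so vanishes. Thus $H$ is irreducible.

It follows that $H_\CC$ is a sum of Galois conjugate simple modules, of dimension $1$ or $7$. Suppose that they have dimension $1$. An orthogonal representation of odd dimension which is a sum of characters contains the zero character. All the characters would then be zero, although $h\neq0$. So $H_\CC$ is irreducible.

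Since $7$ is prime, $\mathfrak g_\CC$ is simple, and it is one of $\mathfrak{sl}_2$, $\mathfrak g_2$, $\mathfrak{so}_7$. In the first two cases, a nonzero semisimple element has rank at least $4$ on $H_\CC$, whereas $h$ has rank $2$. Hence $F$ is invariant under $\mathfrak{so}_7$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:abs}, assuming Theorem~\ref{thm:list}]
A very general torus $T$ has $\NS(T)=0$ and $\End(T)=\ZZ$. Theorem~\ref{thm:abs} holds for $K_{n-1}(T)$ by Theorem~\ref{thm:list}, and so for every $X$ by Lemma~\ref{lem:transport} and (V3).

For any subvariety $Z$, the polynomial $F_Z$ is rational, and it is annihilated by $h$ because $[Z]$ is a Hodge class. If $X$ has Picard number zero, Lemmas~\ref{lem:hodge} and~\ref{lem:criterion} show that $Z$ is absolutely trianalytic. This gives Theorem~\ref{thm:main}.
\end{proof}

\section{The global structure of a subvariety}\label{sec:global}

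From now until the end of Section~\ref{sec:proof}, let $T=V/\Lambda$ have $\NS(T)=0$ and $\End(T)=\ZZ$. Let $\pi\colon T^{[n]}\to T^{(n)}$ be the Hilbert--Chow map. We fix an absolutely trianalytic subvariety $Z\subset K$ of dimension $2d>0$.

The torus $T$ is simple and not projective. So the subtori of $T^n$ are the tori $T\otimes Q$, for saturated sublattices $Q\subset\ZZ^n$. All subquotients of $T^n$ are isogenous to powers of $T$, and have algebraic dimension zero. By Ueno's theorem \cite[Theorem~10.9]{Ueno}, a subvariety of a complex torus is a bundle with fibre a subtorus, whose base lies in a translate of an abelian subvariety of the quotient torus. Hence every subvariety of $T^n$ is a translate of some $T\otimes Q$.

We will use the following observation twice.

\begin{lemma}\label{lem:finite}
If $\sigma$ is generically nondegenerate on a subvariety $Y\subset K$, then $\dim\pi(Y)=\dim Y$.
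\end{lemma}

\begin{proof}
We have $\int_Y(\sigma\bar\sigma)^{\dim Y/2}\neq0$, and the class of $\sigma$ is pulled back from $T^{(n)}$.
\end{proof}

\subsection{Parametrization by a torus.}\label{ss:param}
Let $A\subset T^n$ be an irreducible component of the preimage of $\pi(Z)$. It is a translate of $T\otimes Q$, and $Q$ has rank $d$ by Lemma~\ref{lem:finite}.

Let $\XX$ be the set of distinct maps $x\colon A\to T$ among the $n$ coordinate projections, and let $t_x$ be the multiplicity of $x$. Each $x$ is affine, with linear part $\ell_x\in Q^\vee$. The $\ell_x$ span $Q^\vee$, and since $Z\subset K$ we have
\begin{equation}\label{eq:bary}
\sum_{x\in\XX} t_x\ell_x=0.
\end{equation}
Let $A^\circ\subset A$ be the open set on which the maps $x\in\XX$ take distinct values.

\begin{lemma}\label{lem:param}
There are subschemes $\xi_x\subset T$ of length $t_x$, supported at $0$, such that
\[
f(a)=\bigsqcup_{x\in\XX}\bigl(\xi_x+x(a)\bigr),\qquad a\in A^\circ,
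\]
defines a dominant meromorphic map $f\colon A\dashrightarrow Z$.
\end{lemma}

\begin{proof}
Let $H_t$ be the projective variety of length $t$ subschemes supported at $0$. In $A\times\prod_x H_{t_x}\times Z$, consider the analytic set of triples $(a,(\xi_x),\zeta)$ such that $\pi(\zeta)$ is the image of $a$ and $\xi_x+x(a)\subset\zeta$ for all $x$. Its fibre over $a\in A^\circ$ is identified with the corresponding fibre of $\pi|_Z$. So it has an irreducible component which is generically finite over $A$ and dominates $Z$. Like $A$, this component has algebraic dimension zero. Its map to $\prod_x H_{t_x}$ is therefore constant.
\end{proof}

We call $\xi_x$ the \emph{label} of $x$. Let $W$ be the finite group of affine automorphisms of $A$ which permute $\XX$ and preserve the labels.

Suppose that $f(a)=f(a')$. Then $a$ and $a'$, viewed in $T^{\XX}$, differ by a label preserving permutation of $\XX$. If $a$ is general, this permutation preserves $A$. Thus $f$ induces a bimeromorphic map $A/W\dashrightarrow Z$. Its inverse
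\[
\rho\colon\widetilde Z\to A/W
\]
is holomorphic, because $\widetilde Z$ is normal and the composite of $\rho$ with the finite map $A/W\to T^{(n)}$ is holomorphic.

\subsection{Collisions and reflections.}

\begin{lemma}\label{lem:collision}
Let $x,x'\in\XX$ be distinct, and let $H$ be a connected component of $\{x=x'\}\subset A$. Then $H$ is fixed pointwise by a nontrivial element of $W$.
\end{lemma}

\begin{proof}
Suppose not. Then a general point $a\in H$ has trivial stabilizer, and we may identify a neighbourhood $U$ of $a$ with an open subset of $A/W$.

By (V2), the form $\sigma^d$ vanishes nowhere on the manifold $\widetilde Z$. Its pullback to $A$ is a nonzero holomorphic form of top degree on a torus, so it also vanishes nowhere. Hence the Jacobian of $\rho$ has no zeros over $U$. As $\rho$ is proper and bimeromorphic, it is an isomorphism over $U$, and $f$ extends holomorphically to $U$.

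We obtain a subspace of $U\times T$ which is finite and flat over $U$, and hence Cohen--Macaulay. Its irreducible components are the graphs of the elements of $\XX$. At least two of them pass through $(a,x(a))$, and any two meet in codimension at least $2$. This contradicts Hartshorne's theorem that the spectrum of a Cohen--Macaulay local ring is connected in codimension one \cite{Har}.
\end{proof}

Since $\End(T)=\ZZ$, the linear parts of the elements of $W$ lie in $\GL(Q)$. Fix a $W$-invariant inner product on $Q^\vee_\RR$ and write
\[
\langle\lambda,\mu\rangle=2(\lambda,\mu)/(\mu,\mu).
\]
The element provided by Lemma~\ref{lem:collision} has finite order, and its linear part is nontrivial and fixes the hyperplane $\ker(\ell_x-\ell_{x'})$. That linear part is therefore the orthogonal reflection in $\ell_x-\ell_{x'}$.

It is convenient to pass to the universal cover $\widetilde A$. Let $\widetilde\XX$ be the set of all lifts $\widetilde A\to V$ of elements of $\XX$, with their labels. Let $x,x'\in\widetilde\XX$ have different linear parts. By Lemma~\ref{lem:collision}, the affine subspace $\{x=x'\}$ is fixed by a reflection which lifts an element of $W$. This reflection permutes $\widetilde\XX$, preserving labels, by
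\begin{equation}\label{eq:reflect}
y\longmapsto y-\langle\ell_y,\ell_x-\ell_{x'}\rangle\,(x-x').
\end{equation}
Indeed, the image of $y$ and the right hand side have the same linear part, and they agree on $\{x=x'\}$.

\subsection{The two configurations.}

\begin{proposition}\label{prop:config}
There are a finite subgroup $\Gamma\subset T$, a torsion point $c\in T$, and a nonempty subscheme $\xi$ supported at $0$, such that $Z$ is the closure of one of the following families.
\begin{itemize}
\item[(A)] We have $d\geq2$, and the members are
\[
\bigsqcup_{i=0}^d\ \bigsqcup_{\gamma\in\Gamma}(\xi+y_i+\gamma),
\]
for general $y_i\in T$ subject to $\sum y_i=c$.
\item[(B)] The members are
\[
\bigsqcup_{i=1}^d\ \bigsqcup_{\gamma\in\Gamma}\bigl((\xi+y_i+\gamma)\sqcup(\xi+c-y_i+\gamma)\bigr)\ \sqcup\ \bigsqcup_{p\in P}(\xi_p+p),
\]
for general $y_i\in T$. Here $P=\{p\in T:2p\in c+\Gamma\}$, and the $\xi_p$ are fixed, possibly empty, subschemes supported at $0$.
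\end{itemize}
\end{proposition}

\begin{proof}
Let $\Phi=\{\ell_x\}$, and let $\Phi_1\subset\Phi$ be the set of elements of maximal length. We scale this length to be $1$. By \eqref{eq:bary}, the differences of elements of $\Phi$ span $Q^\vee_\RR$. The reflections in these differences are linear parts of elements of $W$, so the only $W$-invariant vector is $0$. In particular
\begin{equation}\label{eq:sum}
\sum_{\ell\in\Phi_1}\ell=0,
\end{equation}
and $\Phi_1$ has at least two elements. For $\ell\neq\ell'$ we record the identity
\begin{equation}\label{eq:N}
\langle\ell,\ell-\ell'\rangle=1+\frac{|\ell|^2-|\ell'|^2}{|\ell-\ell'|^2}.
\end{equation}
If $\ell_x$ and $\ell_{x'}$ are distinct elements of $\Phi_1$, it shows that \eqref{eq:reflect} exchanges $x$ and $x'$. So $W$ is transitive on $\Phi_1$, and all functions with linear part in $\Phi_1$ have the same label $\xi$.

\smallskip
\emph{Step 1: integrality.}
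For $\lambda\in\Phi$, let $\Lambda_\lambda$ be the group of $b\in V$ such that adding $b$ preserves the set of functions in $\widetilde\XX$ with linear part $\lambda$. It contains $\Lambda$ with finite index. By transitivity, it is the same lattice $\Lambda_1$ for all $\lambda\in\Phi_1$.

Suppose that $x$ and $x+b$ lie in $\widetilde\XX$, and let $x'\in\widetilde\XX$ have linear part $\ell'\neq\ell_x$. The reflections for the pairs $(x,x')$ and $(x+b,x')$ compose to
\[
y\longmapsto y+\langle\ell_y,\ell_x-\ell'\rangle\,b.
\]
Hence
\begin{equation}\label{eq:lattice}
\langle\lambda,\ell_x-\ell'\rangle\,b\in\Lambda_\lambda\qquad\text{for all }\lambda\in\Phi.
\end{equation}

We draw two conclusions. First take $\lambda=\ell_x$ and $\ell'$ in $\Phi_1$. Then \eqref{eq:lattice} says that $b\in\Lambda_1$. So the elements of $\XX$ with a given linear part in $\Phi_1$ form a single coset of $\Gamma=\Lambda_1/\Lambda$.

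Next take $\lambda,\ell_x\in\Phi_1$ and let $b$ run through $\Lambda_1$. A real number which multiplies a lattice into itself is an integer, so
\begin{equation}\label{eq:integral}
\langle\lambda,\ell-\ell'\rangle\in\ZZ\qquad\text{for }\lambda,\ell\in\Phi_1,\quad\ell'\in\Phi\setminus\{\ell\}.
\end{equation}

\smallskip
\emph{Step 2: the long vectors.}
Let $\lambda,\ell,\ell'\in\Phi_1$ be distinct. Consider the integer
\[
N=\langle\lambda,\ell-\ell'\rangle=\frac{|\lambda-\ell'|^2-|\lambda-\ell|^2}{|\ell-\ell'|^2}.
\]
If $N\neq0$, then $\lambda'=\lambda-N(\ell-\ell')$ is another element of $\Phi_1$, and $\langle\ell,\lambda-\lambda'\rangle=1/N$ is also an integer. So $N\in\{0,\pm1\}$.

Apply this to a triangle in $\Phi_1$ with squared sides $e_1\leq e_2\leq e_3$. From $(e_2-e_1)/e_3\in\ZZ$ we get $e_1=e_2$, and then $(e_3-e_1)/e_1\in\{0,1\}$. Thus every triangle is equilateral or right isosceles.

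Let $\kappa$ be the smallest inner product of two elements of $\Phi_1$. Call $\ell$ and $\ell'$ \emph{partners} if $(\ell,\ell')=\kappa$. By transitivity every element has a partner. If $\ell,\ell'$ are partners and $\lambda$ is a third element, then $\ell\ell'$ is a longest side of the triangle they form. Therefore
\[
(\lambda,\ell)=(\lambda,\ell')\in\{\kappa,(1+\kappa)/2\}.
\]
If any two elements are partners, then $\Phi_1$ is the vertex set of a regular simplex.

Otherwise, take distinct $\ell,\lambda$ which are not partners, and let $\ell',\lambda'$ be any partners of $\ell,\lambda$. The four products of $\ell$ or $\ell'$ with $\lambda$ or $\lambda'$ all equal $(1+\kappa)/2$. Hence
\[
|\ell+\ell'-\lambda-\lambda'|^2=2(2+2\kappa)-4(1+\kappa)=0.
\]
This shows that the partner of $\ell$ is unique. By transitivity all partners are unique, and the same equation shows that all pairs of partners have the same sum. That sum is $0$ by \eqref{eq:sum}. So $\kappa=-1$, and $\Phi_1$ consists of an orthonormal set and its negative.

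\smallskip
\emph{Step 3: the short vectors.}
Let $\mu\in\Phi\setminus\Phi_1$ and $\ell\in\Phi_1$. By \eqref{eq:N} and \eqref{eq:integral}, $N=\langle\ell,\ell-\mu\rangle$ is an integer with $N\geq2$. The vector $\ell^*=\ell-N(\ell-\mu)$ lies in $\Phi_1$, and so
\[
(\mu,\ell)=1-\frac1N+\frac{(\ell^*,\ell)}N\geq1-\frac2N\geq0.
\]
By \eqref{eq:sum}, equality holds for every $\ell$. Then $N=2$ and $\ell^*=-\ell$. We conclude that $\mu=0$ and $\Phi_1=-\Phi_1$.

Since $\Phi$ spans $Q^\vee_\RR$, two cases remain. In the first, $d\geq2$ and $\Phi$ is a regular simplex with $d+1$ vertices. In the second, $\Phi\setminus\{0\}=\{\pm\epsilon_1,\dots,\pm\epsilon_d\}$ for an orthonormal basis $\epsilon_1,\dots,\epsilon_d$.

\smallskip
\emph{Step 4: the constant terms.}
In the first case, choose $y_0,\dots,y_d\in\XX$ whose linear parts are the vertices. Their sum is a constant $c$, and they map $A$ onto $\{\sum y_i=c\}\subset T^{d+1}$. By Step~1, $\XX$ is the union of the cosets $y_i+\Gamma$. This is (A).

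In the second case, choose $y_i\in\XX$ with linear part $\epsilon_i$. Together they map $A$ onto $T^d$. An element of $\XX$ with linear part $-\epsilon_1$ can be written as $c-y_1$. A reflection exchanging $y_1$ and $y_i$ shows that $c-y_i\in\XX$. If $p\in\XX$ is constant, apply \eqref{eq:reflect} with $x=y$ a lift of $y_1$ and $x'$ a lift of $p$. This gives $2p-y_1\in\XX$, so $2p\in c+\Gamma$. This is (B).

Finally, the condition $\Sigma=0$ gives $\operatorname{length}(\xi)\,|\Gamma|\,c\in\Gamma$ in case (A). After doubling, it gives $nc\in\Gamma$ in case (B). So $c$ is torsion.
\end{proof}

\subsection{The labels are fat points.}
We identify the germ of $T$ at $0$ with that of $V$. Then $\GL(V)$ acts on the subschemes supported at $0$.

\begin{proposition}\label{prop:fat}
The ideal of each label is a power of the maximal ideal.
\end{proposition}

\begin{proof}
Let $Y\subset K$ be the union of the supports of all effective cycles with homology class $[Z]$. We first show that $\dim Y=2d$.

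Fix a hyperk\"ahler metric. Let $\sum m_iZ_i$ be an effective cycle of class $[Z]$ which is analytic for some induced structure $L$. For every $L'$ we have $F_{Z_i}(\omega_{L'})\leq F_{Z_i}(\omega_L)$, and the weighted sums of the two sides agree. By (V1), each $Z_i$ is trianalytic. So the set of these cycles does not depend on $L$. For $L=I$ the argument applies to every metric, so the $Z_i$ are absolutely trianalytic.

On a compact K\"ahler manifold, the effective cycles in a given class form a compact analytic space \cite{Fuj}. Hence $Y$ is a closed analytic subset for every $L$. Its tangent spaces at general points are therefore quaternionic, and Lemma~\ref{lem:finite} gives $\dim Y=\dim\pi(Y)$. By Proposition~\ref{prop:config}, there are only countably many possibilities for the sets $\pi(Z_i)$, and they have dimension $2d$. Thus $\dim Y=2d$.

Now let $\varphi\in\GL(V)$. Replace each label $\xi_x$ in Lemma~\ref{lem:param} by $\varphi\xi_x$, and call the resulting map $f_\varphi$. Let $Z_\varphi\subset K$ be the closure of $f_\varphi(A^\circ)$. We claim that $Z_\varphi$ is a cycle of class $[Z]$.

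Let $o\in T^{(n)}$ have support $\{p_i\}$. For small $v\in V$, the rule $p_i+v\mapsto p_i+\varphi v$ induces a biholomorphism between neighbourhoods of $\pi^{-1}(o)$ in $T^{[n]}$, which depends holomorphically on $\varphi$. If $a\in A$ lies over $o$ and $w\in V\otimes Q$ is small, it sends $f(a+w)$ to $f_\varphi(a+\varphi w)$. So it carries the germ of $Z$ along $\pi^{-1}(o)$ to that of $Z_\varphi$. The $Z_\varphi$ therefore form an analytic family which is locally a product over the connected group $\GL(V)$. This proves the claim.

It follows that $Z_\varphi\subset Y$. Since $\dim Y=\dim\pi(Z)$, the fibre of $Y$ over a general point of $\pi(Z)$ is finite. For general $a\in A$, the connected set $\{f_\varphi(a):\varphi\in\GL(V)\}$ is thus a single point. So the labels are $\GL(V)$-invariant. An invariant ideal is homogeneous, and the symmetric powers of $V^\vee$ are irreducible. Hence it is a power of $\mm$.
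\end{proof}

\section{The local degree}\label{sec:local}

On a Hilbert scheme of $N$ points on a surface, let $\delta=-c_1(\OO^{[N]})$, where $\OO^{[N]}$ is the tautological bundle. The class $\delta$ is additive under disjoint unions of subschemes.

Fix integers $k\geq1$ and $j\geq0$. For $a\geq0$ put $k_a=\max(k-a,0)$ and $j_a=\max(j-a,0)$, and define
\[
D(k,j)=\sum_{a\geq0}k_a(k_a+2j_a).
\]
Let $C\cong\PP(V)$ be the exceptional curve in the minimal resolution of $V/\{\pm1\}$.

\begin{proposition}\label{prop:local}
The map $\pm v\mapsto\mm_v^k\cap\mm_{-v}^k\cap\mm_0^j$, defined for $v\neq0$, extends to a morphism from the minimal resolution of $V/\{\pm1\}$ to the Hilbert scheme of $V$. The degree of $\delta$ on $C$ is $-D(k,j)$.
\end{proposition}

\begin{proof}
The composite with the Hilbert--Chow map is a morphism, and the Hilbert--Chow map is proper. So the indeterminacy locus is a finite subset of $C$. It is invariant under $\GL(V)$, which acts transitively on $C$, so it is empty.

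The pullback of $\det\OO^{[N]}$ to $C$ is $\operatorname{SL}(V)$-equivariant. We may therefore read off its degree from the weight of a maximal torus at one fixed point. Choose coordinates $z,w$ on $V$, of weights $-1,1$, and let $v=(0,\varepsilon)$. The ideal is
\[
\bigoplus_{a\geq0}z^a\,(w^2-\varepsilon^2)^{k_a}\,w^{j_a}\,\CC[w].
\]
Its limit as $\varepsilon\to0$ is a monomial ideal. The quotient has the basis $z^aw^b$ with $0\leq b<2k_a+j_a$, so its determinant has weight
\[
\sum_{a\geq0}\left[\binom{2k_a+j_a}2-a(2k_a+j_a)\right].
\]
The monomials of degree less than $k$ are symmetric in $z$ and $w$, so $\sum ak_a=\sum\binom{k_a}2$. The same holds for $j$. The weight is therefore
\[
\sum_{a\geq0}\left[\binom{2k_a+j_a}2-2\binom{k_a}2-\binom{j_a}2\right]=\sum_{a\geq0}\bigl(k_a^2+2k_aj_a\bigr)=D(k,j).
\]
For $(k,j)=(1,0)$ the weight is $1$ and the line bundle is $\OO_{\PP(V)}(1)$. This fixes the normalization.
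\end{proof}

In Appendix~\ref{app:ineq} we prove that, with $t=k(k+1)/2$ and $u=j(j+1)/2$,
\begin{equation}\label{eq:ineq}
D(k,j)^2\leq t^2(t+8u),\qquad\text{with equality if and only if }k=1.
\end{equation}

\section{Proof of Theorem~\ref{thm:list}}\label{sec:proof}

We keep the notation of Proposition~\ref{prop:config}, and put $g=|\Gamma|$ and $T'=T/\Gamma$. By Proposition~\ref{prop:fat}, $\xi$ has ideal $\mm^k$ and length $t=k(k+1)/2$. In case (B), $\xi_p$ has ideal $\mm^{j_p}$ and length $u_p=j_p(j_p+1)/2$. We will show that $k=1$ and that $j_p$ is constant on $\Gamma$-orbits.

\subsection{Comparison of quadratic forms.}
A class $\alpha$ of degree two on a surface determines a class $\alpha^{[m]}$ on the Hilbert scheme of $m$ points. It is pulled back from the class on the symmetric product which lifts to $\sum\operatorname{pr}_i^*\alpha$. On $K_{m-1}(T)$ with $m\geq3$, and on $S^{[m]}$ for a $K3$ surface $S$, these classes and $\delta$ span $H^2$. The Beauville--Bogomolov forms are, respectively,
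\[
q(\alpha^{[m]}+s\delta)=\alpha^2-2ms^2,\qquad q(\alpha^{[m]}+s\delta)=\alpha^2-2(m-1)s^2;
\]
see \cite{Bea,Rap}. For $m\geq2$, let $C_0$ be the curve obtained by varying the direction of one double point while the other points stay fixed and general. Then $\delta\cdot C_0=-1$.

In case (A), let $M\cong K_d(T')$ be the fibre of the summation map of $T'^{[d+1]}$ over the image $\bar c$ of $c$. In case (B), let $S$ be the Kummer $K3$ surface resolving the quotient of $T'$ by $\bar y\mapsto\bar c-\bar y$, and let $M=S^{[d]}$. In both cases Proposition~\ref{prop:config} gives a meromorphic map
\[
\phi\colon M\dashrightarrow K
\]
which is bimeromorphic onto $Z$.

The compact hyperk\"ahler manifold $\widetilde Z$ is thus bimeromorphic to $M$, so it is irreducible hyperk\"ahler. A bimeromorphic map between irreducible hyperk\"ahler manifolds is an isomorphism in codimension one, and induces a Hodge isometry on $H^2$ \cite[Lemma~2.6]{Huy1}. Let
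\[
\phi^*\colon H^2(K)\to H^2(\widetilde Z)\cong H^2(M)
\]
be the composite. It is the usual pullback on the open set where $\phi$ is holomorphic.

By Lemma~\ref{lem:criterion} and the Fujiki relation on $\widetilde Z$, the polynomial $q_M(\phi^*\beta)^d$ is a multiple of $q(\beta)^d$. Hence there is a constant $\nu$ such that $q_M(\phi^*\beta)=\nu\,q(\beta)$ for all $\beta$. In particular
\begin{equation}\label{eq:compare}
q_M(\phi^*\delta)=-2n\nu.
\end{equation}
We compute $\nu$ from the classes $\alpha^{[n]}$, and we compute $\phi^*\delta\in\NS(M)$ from its degrees on curves. We write $\delta_M$ for the class $\delta$ on $M$.

\subsection{Case (A).}
Here $n=(d+1)tg$. We have $\phi^*\alpha^{[n]}=\bar\alpha^{[d+1]}$, where $\bar\alpha\in H^2(T',\RR)$ pulls back to $tg\,\alpha$ on $T$. This can be checked on $\{\sum y_i=c\}\subset T^{d+1}$. Since $T\to T'$ has degree $g$, we get $\nu=t^2g$.

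As $\NS(T')=0$, the class $\phi^*\delta$ is a multiple of $\delta_M$. Near $C_0\subset M$, pairs of fat points collide at $g$ different places of $T$. By Proposition~\ref{prop:local}, $\phi$ is holomorphic near $C_0$ and
\[
\phi^*\delta=gD(k,0)\,\delta_M.
\]
Equation~\eqref{eq:compare} becomes
\[
-2(d+1)g^2D(k,0)^2=-2(d+1)g^2t^3.
\]
By \eqref{eq:ineq}, $k=1$.

\subsection{Case (B).}
Here $|P|=16g$ and $n=2dtg+\sum_{p\in P}u_p$. We have $\phi^*\alpha^{[n]}=\bar\alpha^{[d]}$, where $\bar\alpha\in H^2(S,\RR)$ comes from the class on the singular Kummer surface which pulls back to $2tg\,\alpha$ on $T$. The quotient map from $T$ has degree $2g$, so $\nu=2t^2g$.

The surface $S$ has $16$ exceptional curves $E_{\bar p}$, indexed by $\bar p\in P/\Gamma$. The space $\NS(M)_\QQ$ is spanned by the classes $E_{\bar p}^{[d]}$ and by $\delta_M$, which is zero if $d=1$. Let $C_{\bar p}\subset M$ be the curve on which one point runs through $E_{\bar p}$ while the others stay fixed and general. Then
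\[
E_{\bar p}^{[d]}\cdot C_{\bar p}=-2,\qquad \delta_M\cdot C_0=-1,
\]
and the other pairings between these classes and these curves vanish.

Near $C_{\bar p}$, two fat points collide with $\xi_p+p$ at each of the $g$ points $p$ of the orbit $\bar p$. Near $C_0$, pairs of fat points collide at $2g$ places outside $P$. By Proposition~\ref{prop:local}, $\phi$ is holomorphic near these curves, and
\[
\phi^*\delta=2gD(k,0)\,\delta_M+\frac12\sum_{\bar p}D_{\bar p}\,E_{\bar p}^{[d]},\qquad\text{where }D_{\bar p}=\sum_{p\in\bar p}D(k,j_p).
\]
After multiplication by $-2$, Equation~\eqref{eq:compare} becomes
\begin{equation}\label{eq:B}
16(d-1)g^2D(k,0)^2+\sum_{\bar p}D_{\bar p}^2=16d\,g^2t^3+8gt^2\sum_{p\in P}u_p.
\end{equation}

By \eqref{eq:ineq}, the first term on the left is at most $16(d-1)g^2t^3$. By the Cauchy--Schwarz inequality and \eqref{eq:ineq},
\[
\sum_{\bar p}D_{\bar p}^2\ \leq\ g\sum_{p\in P}D(k,j_p)^2\ \leq\ 16g^2t^3+8gt^2\sum_{p\in P}u_p.
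\]
These bounds add up to the right hand side of \eqref{eq:B}, so all the inequalities are equalities. The last one forces $k=1$. The one before it forces $D(1,j_p)=2j_p+1$ to be constant on each orbit $\bar p$.

Thus, in both cases, $Z$ is the subvariety defined by an admissible datum.

\subsection{Admissible data give fixed loci.}
Conversely, let $Z$ be defined by an admissible datum, and let $\zeta\in Z$ be general. In case (A) put $G=\Gamma$. In case (B), let $G$ be generated by $\Gamma$ and $y\mapsto c-y$, where $c\in T$ lifts $\bar c$.

The group $G$ fixes $\zeta$. A map $y\mapsto\pm y+b$ which fixes a point of $K$ satisfies $nb=0$, so $G\subset\Aut_0(K)$.

The subscheme $\zeta$ consists of reduced free $G$-orbits and, in case (B), of fat points. The stabilizer of the support of a fat point acts near it as $\{\pm1\}$. The tangent space to the Hilbert scheme at $\mm^j$ has dimension $j(j+1)$, so it coincides with its subspace
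\[
\operatorname{Hom}(\mm^j/\mm^{j+1},\ \mm^{j-1}/\mm^j).
\]
The element $-1$ acts on this space by $-1$. The fat points therefore have no invariant deformations.

It follows that every $G$-invariant subscheme near $\zeta$ is obtained by moving the free orbits. In case (B), all of these subschemes lie in $Z$. In case (A), the condition $\Sigma=0$ forces $\sum\bar y_i$ to be locally constant, so those which lie in $K$ lie in $Z$. Hence $Z$ is a component of $K^G$. By Lemma~\ref{lem:transport}, it is smooth and absolutely trianalytic.

The manifold $Z$ is bimeromorphic to $M$. Bimeromorphic irreducible hyperk\"ahler manifolds are deformation equivalent \cite[Theorem~2.5]{Huy2}, so $Z$ has type $\Kum_d$ in case (A) and $K3^{[d]}$ in case (B).

It remains to see that $Z$ determines the datum. It determines the labelled set $\XX$ of Section~\ref{sec:global} up to isomorphism. Case (B) is the one in which $\Phi=-\Phi$. The group $\Gamma$ is the set of constant differences of nonconstant elements of $\XX$. The point $\bar c$ is the image of the constant sums $y_0+\dots+y_d$ in case (A), and of $y_1+(c-y_1)$ in case (B). The $j_{\bar p}$ are given by the labels. Theorem~\ref{thm:list} follows. \qed

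\section{Proof of Theorem~\ref{thm:count} and the corollaries}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Under the moves of (V3), an absolutely trianalytic submanifold stays the same subset and varies in its own twistor family. So the numbers and deformation types are the same for $X$ as for $K$, and we have to count admissible data.

For each factorization $n=gm$ there are $s(g)$ choices of $\Gamma$. Multiplication by $g$ on $T$ factors as $\psi\circ\theta$, where $\psi\colon T'\to T$ is an isogeny of degree $g^3$. For $\bar\zeta\in T'^{[m]}$ we have
\[
\Sigma(\theta^{-1}\bar\zeta)=\psi(\Sigma\bar\zeta)+m\sum_{\gamma\in\Gamma}\gamma.
\]
So admissibility says that $\Sigma\bar\zeta$ lies in a certain set of $g^3$ points of $T'$. In case (A) we have $\Sigma\bar\zeta=\bar c$, which gives $g^3$ data.

In case (B), choose $\bar p_0$ with $2\bar p_0=\bar c$. Write $j_\epsilon=j_{\bar p_0+\epsilon}$ for the $2$-torsion points $\epsilon\in T'[2]$. Each datum corresponds to $16$ pairs $(\bar p_0,(j_\epsilon))$, and there are $r(m-2d)$ choices of $(j_\epsilon)$. Moreover
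\[
\Sigma\bar\zeta=m\bar p_0+\sum_{\epsilon\in T'[2]}\frac{j_\epsilon(j_\epsilon+1)}2\,\epsilon.
\]
For each $(j_\epsilon)$ there are thus $g^3m^4$ admissible points $\bar p_0$. This gives the stated formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
A class which is not orthogonal to all the $\omega_L$ has type $(1,1)$ for only two values of $L$. So $(X,L)$ has Picard number zero for all but countably many $L$. Now apply Theorem~\ref{thm:main} to such an $(X,L)$, and use Lemma~\ref{lem:transport}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
Let $Z\subset X^N$ have positive dimension. Apply Lemma~\ref{lem:hodge} to the polynomial
\[
\beta\longmapsto\int_Z\Bigl(\sum_k\operatorname{pr}_k^*\beta\Bigr)^{\dim Z}.
\]
By (V1), $Z$ is trianalytic for the product metric. By (V2) and the decomposition theorem \cite{Bea}, the universal cover of $\widetilde Z$ is a product $\CC^e\times\prod M_i$, with the $M_i$ compact irreducible hyperk\"ahler manifolds. Its map to $X^N$ is a totally geodesic immersion.

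Consider a nonconstant projection of this product to $X$. Its image $Z_k$ is one of the subvarieties of Theorem~\ref{thm:main}. Its differential is parallel, so the kernel is a parallel distribution. The projection therefore factors through a local isomorphism
\[
\CC^{e'}\times\prod_{i\in S_k}M_i\longrightarrow Z_k,
\]
for some set $S_k$ of indices, and this map preserves the Levi-Civita connections. Its source is complete, so it is a covering. Since $Z_k$ is simply connected and irreducible hyperk\"ahler, the map is an isomorphism, $e'=0$, and $S_k$ has one element.

As the map to $X^N$ is an immersion, $e=0$ and every index $i$ occurs. Grouping the coordinates according to this index gives the result.
\end{proof}

\appendix

\section{An inequality for fat points}\label{app:ineq}

We use the notation of Section~\ref{sec:local}, so that $t=\sum k_a$ and $u=\sum j_a$.

\begin{lemma}
We have $D(k,j)^2\leq t^2(t+8u)$, with equality if and only if $k=1$.
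\end{lemma}

\begin{proof}
The formula for a sum of cubes gives $\sum k_a^3=t^2$. Split $tu=\sum_{a,b}k_aj_b$ into the terms with $a\leq b$ and those with $a>b$. This gives
\[
tu=\sum_ak_a\frac{j_a(j_a+1)}2+\sum_bj_b\frac{k_b(k_b-1)}2=\frac12\sum_ak_aj_a(k_a+j_a).
\]
Therefore
\[
\sum_ak_a(k_a+2j_a)^2=t^2+8tu.
\]
The Cauchy--Schwarz inequality with weights $k_a$ now yields
\[
D(k,j)^2\leq\Bigl(\sum_ak_a\Bigr)\Bigl(\sum_ak_a(k_a+2j_a)^2\Bigr)=t^2(t+8u).
\]
Equality holds exactly when $k_a+2j_a$ is constant for $0\leq a<k$. This sequence is strictly decreasing, so equality means $k=1$.
\end{proof}

\section{Table of subvarieties}\label{app:table}

The table gives the number of proper positive dimensional subvarieties of each type in a manifold $X$ of type $\Kum_{n-1}$ with Picard number zero. It is computed from Theorem~\ref{thm:count}, using $s(2)=15$, $s(3)=40$, and the values $1,16,120,576,2060$ of $r(0),\dots,r(4)$.

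\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|r|r|r|r|}
\hline
$n$ & $\dim X$ & $K3$ & $K3^{[2]}$ & $K3^{[3]}$ & $\Kum_2$\\ \hline\hline
3 & 4 & 81 & 0 & 0 & 0\\ \hline
4 & 6 & 2040 & 16 & 0 & 0\\ \hline
5 & 8 & 22500 & 625 & 0 & 0\\ \hline
6 & 10 & 177660 & 9720 & 81 & 120\\ \hline
\end{tabular}
\end{center}

\end{document}
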